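# Global Regularity and Scattering for Schrödinger Maps on $\mathbb R^n\times M$ with Small Critical Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be any closed Riemannian manifold, $n\ge3$ and $d=n+\dim M$. We prove global-in-time bilinear estimates, with no loss of derivatives, for magnetic Schrödinger equations on $\mathbb R^n\times M$. We deduce that Schrödinger maps from $\mathbb R^n\times M$ to the sphere are globally regular and scatter when the smooth data are small in the critical space $H^{d/2}$. Smallness in $B^{d/2}_{2,\infty}$ is enough. This carries the global regularity theorem of Bejenaru, Ionescu, Kenig and Tataru to domains with trapped geodesics, where local smoothing fails. Nothing is assumed about the geodesic flow or the spectrum of $M$.

*MSC:* 35Q55, 35B40, 58J47.

## 1 Introduction

We consider the Cauchy problem for the Schrödinger map equation
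$$\partial_t\phi=\phi\times\Delta\phi,\qquad \phi(0)=\phi_0,\tag{1.1}$$
where $\phi:\mathbb R\times X\to\mathbb S^2\subset\mathbb R^3$ and
$$X=\mathbb R^n\times M,\qquad n\ge3,\qquad d=\dim X.$$
Here $M$ is a smooth, closed, connected Riemannian manifold of positive dimension. Equation (1.1) is the Heisenberg model of a ferromagnet. Its critical Sobolev exponent is $d/2$.

Smooth local solutions were constructed by Sulem, Sulem and Bardos [18] and, on closed manifolds, by Ding and Wang [7]. On $\mathbb R^d$, $d\ge3$, Ionescu and Kenig [11] and Bejenaru [1] obtained global solutions for small data in $\dot B^{d/2}_{2,1}$. The space $\dot H^{d/2}$ was reached by Bejenaru, Ionescu and Kenig [2] for $d\ge4$, and by Bejenaru, Ionescu, Kenig and Tataru [3] for $d\ge2$. Li [14] treated compact Kähler targets, and Dodson [8] weakened the smallness condition to one of Besov type.

The proofs in [1, 2, 3, 11, 14] recover the derivative in the nonlinearity by local smoothing. So does the work of Lawrie, Lührmann, Oh and Shahshahani [13] on the hyperbolic plane. On $X$ this effect is absent: if $\varphi$ is a high eigenfunction of $M$, the free evolution of $f\otimes\varphi$ gains no regularity. Tu and Zhou [20] recently studied (1.1) on $\mathbb T^d$, locally in time and above the critical regularity. We know of no published critical result on a domain with trapped geodesics.

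More is known for the cubic Schrödinger equation, which has no derivative in the nonlinearity. Herr, Tataru and Tzvetkov [9] reached the critical space on $\mathbb R^3\times\mathbb T$ and $\mathbb R^2\times\mathbb T^2$, using the explicit spectrum. Tzvetkov and Visciglia [21] proved small data scattering on $\mathbb R^n\times M$ in anisotropic Sobolev spaces.

In this paper we prove small data global regularity for (1.1) at the critical exponent, for every $M$. We keep the magnetic term of the gauged equation in the linear operator and derive bilinear estimates from two virial identities. The first acts in three Euclidean directions. The second acts in the remaining directions, with a weight cut off below the injectivity radius. The error made by this cutoff involves only densities integrated over the cross-section. It is subcritical, so a Strichartz estimate with a loss of derivatives controls it.

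The first identity is that of Planchon and Vega [15], a form of the interaction Morawetz estimate [6]; see [22] for product spaces. Smith [16] and Dodson [8] applied such identities to Euclidean Schrödinger maps. The scheme of bootstrapping bilinear estimates together with lossy Strichartz estimates is used by Ifrim and Tataru [10].

### 1.1 $H^s$ and $B^s_{2,\infty}$

Let $L=\mathrm d\mathrm d^*+\mathrm d^*\mathrm d$ be the Hodge Laplacian. Thus $L=-\Delta$ on functions and $L=-\nabla^j\nabla_j+\mathrm{Ric}$ on 1-forms. The letters $\lambda,\mu,\nu,N$ denote dyadic numbers $\ge1$. Fix $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and put
$$P_{\le N}=\chi(L/N^2),\qquad P_1=P_{\le1},\qquad P_N=P_{\le N}-P_{\le N/2}\quad(N\ge2).$$
For a function or form $f$, define
$$\|f\|_{H^s}^2=\sum_NN^{2s}\|P_Nf\|_2^2,\qquad \|f\|_{B^s_{2,\infty}}=\sup_NN^s\|P_Nf\|_2 .$$
Let $Q=(0,0,1)$, and let $H_Q^\infty$ be the set of maps $\phi:X\to\mathbb S^2$ with $\phi-Q\in H^\infty=\bigcap_sH^s$. We write $\sigma=d/2-1\ge1$. Then
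$$\|\mathrm d\phi\|_{B^\sigma_{2,\infty}}\lesssim\|\phi-Q\|_{B^{d/2}_{2,\infty}}\le\|\phi-Q\|_{H^{d/2}}.\tag{1.2}$$

### 1.2 Main results

**Theorem 1.1.** *Let $X$ be as above and $s_1\ge d$. There is $\varepsilon=\varepsilon(X,s_1)>0$ with the following property. If $\phi_0\in H_Q^\infty$ and $\|\mathrm d\phi_0\|_{B^\sigma_{2,\infty}}\le\varepsilon$, then (1.1) has a unique solution $\phi\in C(\mathbb R;H^\infty_Q)$. Moreover,*
$$\sup_{t\in\mathbb R}\|\mathrm d\phi(t)\|_E\lesssim\|\mathrm d\phi_0\|_E\tag{1.3}$$
*for $E=B^\sigma_{2,\infty}$ and for $E=H^s$, $\sigma\le s\le s_1$.*

By (1.2), this applies whenever $\|\phi_0-Q\|_{H^{d/2}}$ is small. No weight is imposed, and $\phi_0$ need not stay near $Q$.

**Theorem 1.2.** *For the solution $\phi=(\phi^1,\phi^2,\phi^3)$ of Theorem 1.1 there are $u_\pm\in H^{s_1}$ such that*
$$\lim_{t\to\pm\infty}\Big(\|(\phi^1+i\phi^2)(t)-e^{it\Delta}u_\pm\|_{H^{s_1}}+\|\phi^3(t)-1\|_{H^{s_1}}\Big)=0 .$$

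The proof does not cover $n\le2$. We also do not address the continuous extension of the flow to nonsmooth data.

### 1.3 Notations

Implicit constants may depend on $X$, on $s_1$ and on the number of derivatives taken. The symbols $\wedge$ and $\vee$ denote minimum and maximum. Space-time norms and integrals are taken over a compact time interval $I$, and no constant depends on $I$. The letters $j,l$ serve as tensor indices.

We write $X=\mathbb R^3\times Y$ with $Y=\mathbb R^{n-3}\times M$. Points are $z=(x,y)$, and $k=\dim Y=2\sigma-1$. With $\langle x\rangle=(1+|x|^2)^{1/2}$, put
$$\rho[u](x)=\int_Y|u|^2dy,\qquad \|u\|_Z^2=\sup_{x_0\in\mathbb R^3}\int\frac{\rho[u](x)}{|x-x_0|^2}\,dx,\qquad\theta_\nu(x)=\nu^3\langle\nu x\rangle^{-4}.$$
Let $K_\nu$ be the integral operator with kernel $\nu^d(1+\nu\operatorname{dist}(z,z'))^{-10d}$, and let
$$S_\nu u=(K_\nu|u|^2)^{1/2}.$$
Balls of radius $r$ have volume $O(r^d)$ in $X$ and $O(r^k)$ in $Y$. Hence
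$$K_\nu1\lesssim1,\qquad K_\nu K_\mu\lesssim K_{\nu\wedge\mu},\qquad\theta_\nu*\theta_\mu\lesssim\theta_{\nu\wedge\mu},\tag{1.4}$$
$$K_\nu(z,z')\lesssim\nu^k\theta_\nu(x-x'),\qquad\int_YK_\nu(z,z')\,dy\lesssim\theta_\nu(x-x').\tag{1.5}$$
The operator $S_\nu$ is sublinear and bounded on $L^2$. It satisfies $K_\nu|u|\lesssim S_\nu u$, $S_\nu S_\mu u\lesssim S_{\nu\wedge\mu}u$, and
$$\|S_\nu u\|_\infty\lesssim\nu^{d/2}\|u\|_2\wedge\nu^\sigma\|u\|_Z.\tag{1.6}$$

Fix an even integer $J>s_1+1$ and put $w(\lambda,N)=(1\wedge\lambda/N)^J$. A tensor field $h$ has *frequency $\mu$ and majorant $W$* if $|\nabla^jh|\lesssim\mu^jW$ for all $j\ge0$. In a product, majorants multiply and the larger frequency is retained. By Lemma A.1, $P_Nu$ has frequency $N$ and majorant $S_NP_Nu$.

Section 2 contains the Strichartz estimate, and Sections 3 and 4 contain the bilinear estimates. The nonlinearity is estimated in Section 5. The two theorems are proved in Sections 6 and 7. The Appendix treats kernel bounds, the gauge and the local theory.

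## 2 Strichartz estimates with loss

**Proposition 2.1.** *If $u$ is a function or form and $(i\partial_t-L)u=h$, then*
$$\|u\|_{L^2_tZ}\lesssim\|u\|_{L^\infty_tL^2}+\|u\|_{L^\infty_tL^2}^{1/2}\|h\|_{L^1_tL^2}^{1/2}.\tag{2.1}$$

**Proof.** Regard $u$ as a function of $x$ with values in a Hilbert space of sections over $Y$. The part of the propagator acting in $y$ is unitary on this space. Expanding $f$ in an orthonormal basis, we get $\rho[e^{-itL}f]=\sum_j|e^{it\Delta_x}f_j|^2$.

The endpoint estimate of Keel and Tao [12, Theorem 10.1], in its Lorentz form, is $\|e^{it\Delta_x}g\|_{L^2_tL^{6,2}(\mathbb R^3)}\lesssim\|g\|_2$. Since $|x|^{-1}\in L^{3,\infty}(\mathbb R^3)$, it gives $\|e^{-itL}f\|_{L^2_tZ}\lesssim\|f\|_2$.

Let $b=\|u\|_{L^\infty_tL^2}$. Divide $I$ into at most $1+\|h\|_{L^1_tL^2}/b$ intervals, on each of which $\|h\|_{L^1_tL^2}\le b$ (compare [4]). On each of them, Duhamel's formula bounds the $L^2_tZ$ norm by $Cb$. Summing the squares gives (2.1). $\Box$

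**Lemma 2.2.** *We have $\|\rho[u]\|_\infty\lesssim\|u\|_Z\|\nabla_xu\|_Z$.*

**Proof.** Use $\rho(x_0)\lesssim\int|x-x_0|^{-2}|\nabla\rho|\,dx$ and the Cauchy–Schwarz inequality. $\Box$

## 3 Bilinear estimates in the Euclidean directions

We call a complex 1-form $v\in C^1(I;H^\infty)$ an *$(N,b)$-wave* if $v(t)$ lies in the range of $P_N$ and
$$(i\partial_t-L+2i\nabla_B)v=f,\tag{3.1}$$
where $B$ is a real, divergence-free vector field with bounded derivatives and, with $V=S_Nv$,
$$\|v\|_{L^\infty_tL^2}\le b,\qquad\|B\|_\infty\le N,\qquad\iint\Big(|f|V+(|\nabla B|+|B|^2)V^2\Big)dz\,dt\le b^2.\tag{3.2}$$
This class is invariant under the isometries of $\mathbb R^3$. Hermitian products are linear in the first argument, and we put $p_l[v]=\operatorname{Im}\langle\nabla_lv,v\rangle$.

**Lemma 3.1.** *An $(N,b)$-wave satisfies*
$$\partial_t|v|^2+2\operatorname{div}(p+B|v|^2)=2\operatorname{Im}\langle f,v\rangle.\tag{3.3}$$
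*For every real vector field $a(t,z)$ that is bounded together with its derivatives,*
$$\frac d{dt}\int a\cdot p=\int\Big(2\nabla_ja_l\operatorname{Re}\langle\nabla^jv,\nabla^lv\rangle-\tfrac12(\Delta\operatorname{div}a)|v|^2+(\partial_ta+2\nabla_Ba)\cdot p+\mathcal E+\mathcal C\Big).\tag{3.4}$$
*Here $\|\mathcal E\|_{L^1_{t,z}}\lesssim(N\|a\|_\infty+\|\nabla a\|_\infty)b^2$ and $|\mathcal C|\lesssim N|a|V^2$. If $a$ is tangent to $\mathbb R^3$, then $\mathcal C=0$.*

**Proof.** We have $\partial_tv=i\nabla^j\nabla_jv-i\,\mathrm{Ric}\,v-2\nabla_Bv-if$, which gives (3.3). Let $\Gamma=2\nabla_a+\operatorname{div}a$. Integration by parts shows that the left side of (3.4) equals
$$\int\big(\partial_ta\cdot p+\operatorname{Im}\langle\Gamma v,\partial_tv\rangle\big).$$

Insert the formula for $\partial_tv$. The Laplacian gives the first two terms of (3.4). The transport term gives $2(\nabla_Ba-\nabla_aB)\cdot p$. Accordingly we put
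$$\mathcal E=-2\nabla_aB\cdot p+\operatorname{Re}\langle\Gamma v,f\rangle,$$
and bound it by (3.2).

What remains is $-\langle(\nabla_a\mathrm{Ric})v,v\rangle$ and the curvature terms that come from commuting $\nabla_a$ with $\nabla_j$ and $\nabla_B$. Their sum $\mathcal C$ is $O\big(|a|(|v||\nabla v|+(1+|B|)|v|^2)\big)$. It vanishes when $a$ is tangent to the flat factor. $\Box$

Let $\Sigma_s=\{x_1=s\}\subset X$. For two waves $u,v$, define
$$\Theta[u,v](t,s)=\big\|\partial_s\big(u(t,s,\cdot)\otimes\bar v(t,s,\cdot)\big)\big\|_{L^2(\Sigma_s\times\Sigma_s)}.$$
The next estimate is a magnetic version of the one in [15].

**Proposition 3.2.** *Let $u$ be a $(\lambda,b_u)$-wave and $v$ an $(N,b_v)$-wave, with $\lambda\le N$. Then*
$$\iint\Theta[u,v]^2\,ds\,dt\lesssim Nb_u^2b_v^2.\tag{3.5}$$

**Proof.** Let $B_u,f_u$ be the fields attached to $u$. Denote by $m_u,q_u,e_u,\alpha_u,\gamma_u$ the integrals over $\Sigma_s$ of
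$$|u|^2,\qquad p_1[u],\qquad|\partial_1u|^2,\qquad B_u^1|u|^2,\qquad B_u^1\,p_1[u],$$
and use the same notation for $v$. Expanding the square, we find
$$\Theta^2=e_um_v+m_ue_v+\tfrac12m_u'm_v'-2q_uq_v.\tag{3.6}$$

Put $a_u(t,s)=\int\operatorname{sgn}(s-s')m_u(t,s')\,ds'$. Then $|a_u|\le b_u^2$ and $0\le\partial_sa_u=2m_u\lesssim\lambda b_u^2$. By (3.3),
$$\partial_ta_u=-4(q_u+\alpha_u)+O\Big(\int|f_u||u|\,dz\Big).$$
Apply (3.4) to $v$ with the field $a_u\partial_1$, and to $u$ with the field $a_v\partial_1$. Adding the two identities and using (3.6), we obtain
$$\frac d{dt}\int(a_uq_v+a_vq_u)\,ds=4\int\Big(\Theta^2+(m_u\gamma_v-q_u\alpha_v)+(m_v\gamma_u-q_v\alpha_u)\Big)ds+r(t).$$
Both $\|r\|_{L^1}$ and the quantity being differentiated are $O(Nb_u^2b_v^2)$.

The expression $q_u\alpha_v-m_u\gamma_v$ is the imaginary part of the inner product of $\partial_s(u\otimes\bar v)$ with $u\otimes B_v^1\bar v$. Its integral in $(t,s)$ is therefore bounded by
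$$\|\Theta\|_{L^2}\|m_u\|_\infty^{1/2}\big\||B_v||v|\big\|_{L^2_{t,z}}\lesssim N^{1/2}b_ub_v\|\Theta\|_{L^2}.$$
The same bound holds with $u$ and $v$ interchanged. This proves (3.5). $\Box$

In the second estimate below we use a directional bound where $|\xi_1|$ is large and leave the rest to an estimate of Strichartz type. This splitting is used for derivative nonlinear Schrödinger equations by Wang, Han and Huang [23].

**Corollary 3.3.** *Let $u$ be a $(\lambda,b_u)$-wave and $v$ an $(N,b_v)$-wave, with $\lambda,N$ arbitrary. Then*
$$\|\rho[v]\|_{L^2_{t,x}}^2\lesssim Nb_v^4.\tag{3.7}$$
*If $\theta\ge0$ is radial on $\mathbb R^3$ and $W=\theta*\rho[u]$, then*
$$\iint W\rho[\nabla_xv]\,dx\,dt\lesssim\|\theta\|_{L^1_{x_1}L^\infty_{x_2,x_3}}Nb_u^2b_v^2+(\lambda\wedge N)^2\sup_{h\in\mathbb R^3}\iint W(t,x+h)\rho[v]\,dx\,dt.\tag{3.8}$$
*In particular,*
$$\iint(\theta_\nu*\rho[u])\rho[\nabla_xv]\,dx\,dt\lesssim\big(\nu^2N+(\lambda\wedge N)^2(\lambda N)^{1/2}\big)b_u^2b_v^2.\tag{3.9}$$

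**Proof.** By Cauchy–Schwarz, $e_vm_v\ge\frac14(m_v')^2+q_v^2$. Hence (3.6) gives $|m_v'|\le\Theta[v,v]$. Now use (3.5) in an arbitrary direction $\omega\in\mathbb S^2$. By Plancherel's theorem,
$$\iint r^2\big|\widehat{\rho[v]}(t,r\omega)\big|^2dr\,dt\lesssim Nb_v^4.$$
Integration in $\omega$ gives (3.7), as in [15].

For (3.8) it suffices to treat $\partial_1v$. The Fourier transform of $v$ in $x$ is supported in $|\xi|\le2N$. So $\partial_1v$ is the convolution in $x_1$ of $v$ with a kernel of $L^1$ norm $O(N)$. This settles the case $\lambda>N$.

Let $\lambda\le N$, and let $R$ be a large constant. Write $v=v^{\rm lo}+v^{\rm hi}$, where $v^{\rm lo}=\chi(-\partial_1^2/(R\lambda)^2)v$. The same convolution argument bounds the contribution of $v^{\rm lo}$ by the last term of (3.8).

Let $u^h$ be the translate of $u$ by $h$ in $x_1$, and put
$$D^2=\sup_h\iint m_{u^h}\,e_{v^{\rm hi}}\,ds\,dt<\infty.$$
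We use the identity
$$u^h\otimes\partial_s\bar v^{\rm hi}=\partial_s(u^h\otimes\bar v^{\rm hi})-\partial_su^h\otimes\bar v^{\rm hi}.$$
Since $v^{\rm hi}$ is the convolution of $v$ with a measure of bounded mass, (3.5) bounds the first term in $L^2$ by $CN^{1/2}b_ub_v$.

For the second term, write $\partial_1u=\kappa_1*u$ and $v^{\rm hi}=\kappa_2*\partial_1v^{\rm hi}$, with $\|\kappa_1\|_1\lesssim\lambda$ and $\|\kappa_2\|_1\lesssim(R\lambda)^{-1}$. Its norm is then at most $CD/R$. For large $R$ we conclude that $D^2\lesssim Nb_u^2b_v^2$.

The contribution of $v^{\rm hi}$ to (3.8) is at most $\|\theta\|_{L^1_{x_1}L^\infty}D^2$, so (3.8) holds. Finally, (3.9) follows from (3.7) and (3.8). $\Box$

## 4 Bilinear estimates in the trapped directions

The estimates of Section 3 do not see concentration in $y$. We now remedy this. The gain in (4.2) has the same form as the one proved for free waves on flat waveguides in [9].

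**Proposition 4.1.** *Let $\nu\le\lambda\le N$. Let $u$ be a $(\lambda,b_u)$-wave and $v$ an $(N,b_v)$-wave. Assume that*
$$\|\rho[u]\|_{L^1_tL^\infty_x}\lesssim\lambda^{11/6}b_u^2.\tag{4.1}$$
*Then*
$$\big\||v|\,S_\nu u\big\|_{L^2_{t,z}}\lesssim\lambda^\sigma\Big(\frac1\lambda+\frac\nu N\Big)^{1/12}b_ub_v.\tag{4.2}$$

Free waves satisfy (4.1) with the exponent $1$, so the hypothesis allows a substantial loss.

**Proof.** Put $\beta=b_u^2b_v^2$, $W=\theta_\nu*\rho[u]$, $V=S_Nv$, and
$$T_0=\iint W\rho[v]\,dx\,dt,\qquad T_1=\iint W\rho[\nabla_xv]\,dx\,dt.$$
Then $W\lesssim\nu^3b_u^2$. By (1.4) and (1.5), $\iint WV^2dz\,dt\lesssim T_0$. By (3.7), (4.1) and (3.9),
$$T_0\lesssim\big((\lambda N)^{1/2}\wedge\lambda^{11/6}\big)\beta,\qquad T_1\lesssim\lambda^2N\beta.\tag{4.3}$$

*The weight.* Let $r=\operatorname{dist}_Y(y,y')$. Fix a smooth cutoff $\zeta(r)$ that equals $1$ near $0$ and is supported below half the injectivity radius of $Y$. Put
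$$\varrho=(\nu^{-2}+r^2)^{1/2},\qquad\Phi(y,y')=\zeta(r)\varrho .$$
On the support of $\zeta$, the function $r^2/2$ is smooth. Its gradient in $y$ has length $r$, and its Hessian in $y$ is $g_Y+O(r^2)$. Therefore
$$\nabla_y^2\varrho\ge\Big(\frac{1-Cr^2}\varrho-\frac{r^2}{\varrho^3}\Big)g_Y\ge(\nu^{-2}\varrho^{-3}-C)g_Y.$$
It follows that, on all of $Y\times Y$,
$$\nabla_y^2\Phi\ge(\nu\langle\nu r\rangle^{-3}-C)g_Y,\qquad|\nabla^j_{y,y'}\Phi|\lesssim\nu^{j-1}\quad(j\ge1).\tag{4.4}$$

Define a vector field tangent to $Y$ by
$$a(t,z)=\int\theta_\nu(x-x')\,\nabla_y\Phi(y,y')\,|u(t,z')|^2dz'.$$
We have $|p[u]|+|B_u||u|^2\lesssim\lambda(S_\lambda u)^2$. Using (3.3) and integrating by parts in $z'$, we get
$$|\nabla^ja|\lesssim\nu^jW,\qquad|\partial_ta|\lesssim\nu\lambda W+\nu^3\int|f_u||u|\,dz.\tag{4.5}$$
Also $\theta_\nu(x-x')\,\nu\langle\nu r\rangle^{-3}\gtrsim\nu^{1-k}K_\nu(z,z')$. Hence (4.4) gives
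$$\nabla_ja_l\operatorname{Re}\langle\nabla^jv,\nabla^lv\rangle\ge c\nu^{1-k}(S_\nu u)^2|\nabla_yv|^2-CN^2WV^2-C\nu NW|\nabla_xv|V.\tag{4.6}$$

*The error terms.* Integrate (3.4) over $I$. Apart from the first term on the right of (4.6), the contributions are as follows.

- The boundary terms and $\mathcal E$ give $O(\nu^3N\beta)$.
- The last two terms of (4.6) give $O\big(N^2T_0+\nu N(T_0T_1)^{1/2}\big)$.
- The terms $(\Delta\operatorname{div}a)|v|^2$ and $\mathcal C$ give $O\big((\nu^3+N)T_0\big)$.
- The term $\partial_ta\cdot p$ gives $O(\nu\lambda NT_0+\nu^3N\beta)$, by (4.5).
- The term $\nabla_Ba\cdot p$ is $O\big(NW(\nu^2+|B|^2)V^2\big)$, so it gives $O(\nu^2NT_0+\nu^3N\beta)$.

By (1.5), we also have $\nu^{1-k}\iint(S_\nu u)^2|\nabla_xv|^2\lesssim\nu T_1$. Together with (4.3), these bounds yield
$$\begin{aligned}\nu^{1-k}\iint(S_\nu u)^2|\nabla v|^2&\lesssim\nu^3N\beta+(N^2+\nu\lambda N)T_0+\nu N(T_0T_1)^{1/2}+\nu T_1\\&\lesssim N^2\lambda^2\big(\lambda^{-1/6}+(\nu/N)^{1/4}\big)\beta.\end{aligned}$$
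Here we used $T_0\lesssim\lambda^{11/6}\beta$ for the term $N^2T_0$, and $T_0\lesssim(\lambda N)^{1/2}\beta$ elsewhere.

If $N\ge2$, the identity $v=L^{-1}(\mathrm d\mathrm d^*+\mathrm d^*\mathrm d)v$ and Lemma A.1 give $|v|\lesssim N^{-1}S_N\nabla v$. Since $K_NK_\nu\lesssim K_\nu$ and $\nu^{k-1}\lambda^2\le\lambda^{2\sigma}$, we obtain (4.2). If $N=1$, (4.2) follows directly from (1.5) and (4.3). $\Box$

## 5 Nonlinear estimates in the Coulomb gauge

We use the differentiated equation, as in [5, 2]. Let $\phi\in C(I;H_Q^\infty)$ solve (1.1). Let $e_1$ and $e_2=\phi\times e_1$ form an orthonormal frame of $T_\phi\mathbb S^2$, and put $e=e_1+ie_2$. For space or time indices $\alpha,\beta$, define
$$\psi_\alpha=\partial_\alpha\phi\cdot e,\qquad A_\alpha=\partial_\alpha e_1\cdot e_2,\qquad D_\alpha=\nabla_\alpha+iA_\alpha.$$
Then
$$D_\alpha\psi_\beta=D_\beta\psi_\alpha,\qquad F_{\alpha\beta}:=\partial_\alpha A_\beta-\partial_\beta A_\alpha=\operatorname{Im}(\psi_\alpha\bar\psi_\beta),\qquad\psi_t=iD^j\psi_j.$$
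In particular, $F_{tj}=\nabla^l\big(\operatorname{Re}(\psi_l\bar\psi_j)-\frac12g_{lj}|\psi|^2\big)$. From now on $\psi,A,F$ denote the spatial forms.

By Lemma A.3, the frame can be chosen so that
$$A=L^{-1}\mathrm d^*F,\qquad A_t=L^{-1}\nabla^jF_{tj}.\tag{5.1}$$
Thus $\operatorname{div}A=0$. Commuting the derivatives in $D_t\psi_l=iD_lD^j\psi_j$ gives
$$(i\partial_t-L+2i\nabla_A)\psi=(A_t+|A|^2)\psi-iF\psi,\qquad(F\psi)_l=F_{lj}\psi^j.$$
Put $\psi_N=P_N\psi$, $A_\nu=P_\nu A$ and $B_N=P_{\le N}A$. Then $\psi_N$ solves (3.1) with $B=B_N$ and
$$f_N=P_N\big((A_t+|A|^2)\psi-iF\psi\big)-2iP_N\nabla_{A-B_N}\psi-2i[P_N,\nabla_{B_N}]\psi.\tag{5.2}$$

Let $0<\delta\le1$, and let $b_N>0$ be a sequence such that
$$N^\sigma b_N\le\delta,\qquad N^{\sigma-1/4}b_N\text{ is nonincreasing},\qquad N^{s_1+1}b_N\text{ is nondecreasing}.\tag{5.3}$$
Since $\sigma-1/4>1/2$ and $J>s_1+1$,
$$\sum_\lambda w(\lambda,N)\lambda^\gamma b_\lambda\lesssim N^\gamma b_N,\qquad\gamma=0,\tfrac12.\tag{5.4}$$
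Throughout this section we assume that, for all $\nu\le\lambda\le N$,
$$\|\psi_N\|_{L^\infty_tL^2}+N^{-1/2}\|\psi_N\|_{L^2_tZ}\le C_0b_N,\tag{5.5}$$
$$\big\||\psi_N|S_\nu\psi_\lambda\big\|_{L^2_{t,z}}\le C_0\lambda^\sigma\Big(\frac1\lambda+\frac\nu N\Big)^{1/12}b_\lambda b_N.\tag{5.6}$$
*In this section only, implicit constants may depend on $C_0$.*

We introduce the majorants
$$U_\lambda=S_\lambda\psi_\lambda,\qquad\Psi=\sum_\lambda U_\lambda,\qquad\Psi_\nu=\sum_\lambda w(\lambda,\nu)U_\lambda,$$
$$G_1=\langle x\rangle^{-2}*\rho[\psi],\qquad G_\nu=S_\nu\Psi\cdot S_\nu\Psi_\nu\quad(\nu\ge2),\qquad G=\sum_\nu G_\nu.$$
We also write $[g,h]_\nu=\|hS_\nu g\|_{L^2_{t,z}}$. This is symmetric in $g,h$ and subadditive in each argument.

**Lemma 5.1.** *For all $\nu,N$,*
$$\|G_\nu\|_\infty\lesssim\delta^2\nu^2,\qquad\iint GU_N^2\lesssim\delta^2b_N^2,\qquad\|G_\nu U_N\|_{L^1_tL^2}\lesssim\delta^2\nu^{1/2}b_N.\tag{5.7}$$
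*For $\nu\ge2$,*
$$\iint G_\nu\Psi U_N\lesssim\delta^2b_\nu b_N,\qquad\|G_\nu\Psi\|_{L^1_tL^2}\lesssim\delta^2\nu^{1/2}b_\nu.\tag{5.8}$$

**Proof.** We have $S_\nu\Psi\lesssim\sum_\mu S_{\nu\wedge\mu}\psi_\mu$ and $G_1\le\|\psi\|_2^2\wedge\|\psi\|_Z^2$. By (1.6) and (5.5),
$$\|S_\nu\Psi\|_\infty\lesssim\delta\nu,\qquad\|S_\nu\Psi\|_{L^2_tL^\infty}\lesssim\delta\nu^{1/2},\qquad\|G_1\|_\infty+\|G_1\|_{L^1_tL^\infty}\lesssim\delta^2.\tag{5.9}$$
This proves the first bound in (5.7) and disposes of $G_1$.

By (1.4), $[U_\lambda,U_N]_\nu\lesssim[|\psi_\lambda|,|\psi_N|]_{\nu\wedge\lambda\wedge N}$. So (5.6) gives, for $\lambda\le N$ and every $\nu$,
$$[U_\lambda,U_N]_\nu\lesssim\delta b_N\Big(\frac1\lambda+\frac{\nu\wedge\lambda}N\Big)^{1/12}.\tag{5.10}$$
For $\lambda>N$ the same holds with $\lambda$ and $N$ interchanged. Summing in $\lambda$ and then using (5.4), we obtain
$$[\Psi,U_N]_\nu+[\Psi,\Psi_N]_\nu\lesssim\delta b_N.\tag{5.11}$$

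From (5.10) we also get
$$\sum_\nu w(\lambda,\nu)[U_\lambda,U_N]_\nu\lesssim\begin{cases}\delta b_N\big(\lambda^{-1/12}\log(2\lambda)+(\lambda/N)^{1/12}\big),&\lambda\le N,\\ \delta b_\lambda\log(2\lambda/N),&\lambda>N.\end{cases}$$
Therefore $\sum_\nu[\Psi_\nu,U_N]_\nu\lesssim\delta b_N$. For $\nu\ge2$, Hölder's inequality gives
$$\iint G_\nu U_N^2\le[\Psi,U_N]_\nu[\Psi_\nu,U_N]_\nu,\qquad\iint G_\nu\Psi U_N\le[\Psi,U_N]_\nu[\Psi_\nu,\Psi]_\nu,$$
$$\|G_\nu h\|_{L^1_tL^2}\le\|S_\nu\Psi\|_{L^2_tL^\infty}[\Psi_\nu,h]_\nu.\tag{5.12}$$
The remaining assertions follow from these inequalities, (5.9) and (5.11). $\Box$

**Lemma 5.2.** *The fields $\nu A_\nu$ and $P_\nu A_t$ have frequency $\nu$ and majorant $G_\nu$. Moreover,*
$$|f_N|\lesssim K_N\Big(\sum_{\nu,\lambda}w(\nu\vee\lambda,N)G_\nu U_\lambda\Big).\tag{5.13}$$

**Proof.** The product $\psi_\lambda\otimes\bar\psi_\mu$ has frequency $\lambda\vee\mu$ and majorant $U_\lambda U_\mu$. Also,
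$$\sum_{\lambda,\mu}w(\lambda\vee\mu,\nu)K_\nu(U_\lambda U_\mu)\le2K_\nu(\Psi\Psi_\nu)\le2G_\nu\qquad(\nu\ge2).$$
So the first assertion follows from (5.1) and Lemma A.2(i). For $\nu=1$ it follows from Lemma A.1(ii).

Next, write $F=\sum_\nu\mathrm dA_\nu$ and $|A|^2=\sum_\nu A_\nu\cdot(2B_\nu-A_\nu)$. By (5.7), $B_\nu$ and $A_\nu$ have frequency $\nu$ and majorant $\nu$. Thus each of $A_t$, $F$ and $|A|^2$ is a sum over $\nu$ of fields with frequency $\nu$ and majorant $G_\nu$. Lemma A.2(i) now bounds the first term of (5.2) as claimed.

For $\nu>N$, move the derivative onto the kernel of $P_N$. This gives
$$|P_N\nabla_{A_\nu}\psi_\lambda|\lesssim N\nu^{-1}K_N(G_\nu U_\lambda),$$
which bounds the second term of (5.2).

For $\nu\le N$ we have $G_\nu(z)\lesssim(1+N\operatorname{dist}(z,z'))^{10d}G_\nu(z')$. So Lemma A.2(ii) gives
$$|[P_N,\nabla_{A_\nu}]\psi_\lambda|\lesssim K_N(G_\nu U_\lambda).$$
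It remains to gain the factor $w$ when $\nu\vee\lambda<N$. Write $P_N=N^{-J}\Pi L^{J/2}$, where $\Pi=\varphi(L/N^2)$ for a fixed $\varphi\in C_c^\infty$. Then
$$[P_N,\nabla_{A_\nu}]=N^{-J}\Pi[L^{J/2},\nabla_{A_\nu}]+N^{-J}[\Pi,\nabla_{A_\nu}]L^{J/2}.$$
The expression $[L^{J/2},\nabla_{A_\nu}]\psi_\lambda$ is a sum of products $\nabla^jA_\nu\,\nabla^l\psi_\lambda$ with bounded coefficients, where $l\le J$ and $j+l\le J+1$. It is therefore $O\big((\nu\vee\lambda)^JG_\nu U_\lambda\big)$. For the other term, use Lemma A.2(ii) and $|L^{J/2}\psi_\lambda|\lesssim\lambda^JU_\lambda$. $\Box$

**Proposition 5.3.** *Let $h_N=(i\partial_t-L)\psi_N$. Then $\|B_N\|_\infty\lesssim\delta^2N$, and*
$$\iint\Big(|f_N|U_N+(|\nabla B_N|+|B_N|^2)U_N^2\Big)\lesssim\delta^2b_N^2,\tag{5.14}$$
$$\|f_N\|_{L^1_tL^2}+\big\||\nabla B_N|U_N\big\|_{L^1_tL^2}\lesssim\delta^2N^{1/2}b_N,\qquad\|h_N\|_{L^1_tL^2}\lesssim\delta^2Nb_N.\tag{5.15}$$

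**Proof.** By Lemma 5.2,
$$|B_N|\lesssim\sum_{\nu\le N}\nu^{-1}G_\nu,\qquad|\nabla B_N|\lesssim\sum_{\nu\le N}G_\nu.$$
Since $G_\mu\lesssim\mu^2$, we also have $|B_N|^2\lesssim\sum_{\mu\le\nu}(\mu/\nu)G_\nu\lesssim G$. All the stated bounds on $B_N$ now follow from (5.7).

Split the sum in (5.13) according to whether $\nu\le\lambda$ or $\nu>\lambda$:
$$|f_N|\lesssim K_N\Big(\sum_\lambda w(\lambda,N)\sum_{\nu\le\lambda}G_\nu U_\lambda+\sum_{\nu\ge2}w(\nu,N)G_\nu\Psi\Big).$$
We have $K_NU_N\lesssim U_N$. By (5.7) and Cauchy–Schwarz, $\iint GU_\lambda U_N\lesssim\delta^2b_\lambda b_N$. Hence (5.7), (5.8) and (5.4) give both bounds on $f_N$.

Finally, $h_N=f_N-2i\nabla_{B_N}\psi_N$, and
$$\|\nabla_{B_N}\psi_N\|_{L^1_tL^2}\lesssim N\sum_\nu\nu^{-1}\|G_\nu U_N\|_{L^1_tL^2}\lesssim\delta^2Nb_N.\qquad\Box$$

The next estimate shows that a Euclidean derivative of $h_N$ costs less than a factor $N$.

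**Proposition 5.4.** *Assume in addition that every $\psi_N$ is an $(N,2b_N)$-wave. Then*
$$\|\nabla_xh_N\|_{L^1_tL^2}\lesssim\delta^2N^{5/3}b_N.\tag{5.16}$$

**Proof.** Put $U_N'=S_N\nabla_x\psi_N$. We have $h_N=P_{\le2N}(f_N-2i\nabla_{B_N}\psi_N)$, and $\nabla_x$ commutes with $P_{\le2N}$. By (5.15),
$$\|\nabla_xh_N\|_{L^1_tL^2}\lesssim\delta^2N^{3/2}b_N+N\sum_{\nu\le N}\nu^{-1}\|G_\nu U_N'\|_{L^1_tL^2}.$$
The sum has $O(\log2N)$ terms. So it suffices to prove that
$$\|G_\nu U_N'\|_{L^1_tL^2}\lesssim\delta^2\nu N^{1/2}b_N.\tag{5.17}$$

*Case 1: $2\le\nu\le N$.* Put $\tau=\nu\wedge\mu$. By (1.4), (1.5) and (3.9),
$$[U_\mu,U_N']_\nu\lesssim\delta b_N\,\tau^{\sigma-1/2}\mu^{-\sigma}\Big(\tau N^{1/2}+(\mu\wedge N)(\mu N)^{1/4}\Big).$$
We have $\sum_\mu\tau^{\sigma+1/2}\mu^{-\sigma}\lesssim\nu^{1/2}$. Since $\sigma\ge1$, we also have $\tau^{\sigma-1/2}\mu^{-\sigma}\le\nu^{1/2}\mu^{-1}$. Summation in $\mu$ therefore gives $[\Psi,U_N']_\nu\lesssim\delta(\nu N)^{1/2}b_N$. Now (5.17) follows from (5.12) and (5.9).

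*Case 2: $\nu=1$.* Put $W_\mu=\langle x\rangle^{-2}*\rho[\psi_\mu]$. Then $G_1^{1/2}\le\sum_\mu W_\mu^{1/2}$ and $K_NW_\mu\lesssim W_\mu$. By (5.5), $\|W_\mu\|_{L^1_tL^\infty}\lesssim\mu b_\mu^2$. Since $\langle x\rangle^{-2}\in L^1_{x_1}L^\infty_{x_2,x_3}$, (3.8) gives
$$\|G_1^{1/2}U_N'\|_{L^2_{t,z}}\lesssim\sum_\mu\big(N^{1/2}+(\mu\wedge N)\mu^{1/2}\big)b_\mu b_N\lesssim\delta N^{1/2}b_N.$$
Here we used $b_\mu\le\delta/\mu$. Combined with (5.9), this proves (5.17). $\Box$

## 6 Proof of Theorem 1.1

The argument is a bootstrap. The assumptions (5.5) and (5.6) make each $\psi_N$ a wave in the sense of Section 3. The gain in Proposition 5.4 then yields (4.1), and Proposition 4.1 returns (5.6) with a better constant.

**Proof of Theorem 1.1.** We may assume that $\phi_0$ is not constant. Let $\phi$ be the smooth solution on $I=[-T,T]$ given by Proposition A.5, and use the gauge (5.1). By Lemma A.4, $\|\psi(0)\|_E\lesssim\|\mathrm d\phi_0\|_E$ for each space $E$ in (1.3).

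We use a frequency envelope, as in Tao [19]:
$$b_N=\sum_\lambda\omega(\lambda/N)\|\psi_\lambda(0)\|_2,\qquad\omega(r)=r^{\sigma-1/4}\wedge r^{s_1+1}.$$
Then $\|\psi_N(0)\|_2\le b_N$, and the two monotonicity conditions in (5.3) hold. For $\sigma\le s\le s_1$ we have $r^{-s}\omega(r)\le r^{-1/4}\wedge r$. Hence
$$\delta:=\sup_NN^\sigma b_N\lesssim\|\mathrm d\phi_0\|_{B^\sigma_{2,\infty}}\le\varepsilon,\qquad\sum_NN^{2s}b_N^2\lesssim\|\mathrm d\phi_0\|_{H^s}^2.\tag{6.1}$$

Suppose that (5.5) and (5.6) hold, and that $\delta$ is small in terms of $C_0$. By (3.3) and (5.14), $\|\psi_N\|_{L^\infty_tL^2}\le2b_N$. Proposition 5.3 then shows that $\psi_N$ is an $(N,2b_N)$-wave. Thus Proposition 5.4 applies. For small $\delta$ we obtain
$$\|h_N\|_{L^1_tL^2}\le Nb_N,\qquad\|\nabla_xh_N\|_{L^1_tL^2}\le N^{5/3}b_N.$$

From here on the constants are independent of $C_0$. Proposition 2.1, applied to $\psi_N$ and to $\nabla_x\psi_N$, gives
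$$\|\psi_N\|_{L^2_tZ}\lesssim N^{1/2}b_N,\qquad\|\nabla_x\psi_N\|_{L^2_tZ}\lesssim N^{4/3}b_N.\tag{6.2}$$
By Lemma 2.2,
$$\|\rho[\psi_N]\|_{L^1_tL^\infty_x}\lesssim N^{11/6}b_N^2.$$
So Proposition 4.1 applies. We conclude that (5.5) and (5.6) hold with $C_0$ replaced by a constant $C_1=C_1(X,s_1)\ge1$. We fix $C_0=2C_1$ and then choose $\varepsilon$ small.

Let $C(T)$ be the least constant for which (5.5) and (5.6) hold on $[-T,T]$. We have $\psi\in C(I;H^\infty)$ and $b_N\ge b_1N^{-s_1-1}$. Hardy's inequality gives $\|u\|_Z\lesssim\|\nabla_xu\|_2$. Therefore the quotients defining $C(T)$ tend to zero as $N\to\infty$, uniformly in $\nu,\lambda$ and locally uniformly in $T$.

It follows that $C(T)$ is continuous. Since $C(0)\le1$, we get $C(T)\le C_1$ for as long as the solution exists.

By (6.1), $\|\psi(t)\|_E\lesssim\|\mathrm d\phi_0\|_E$. Lemma A.4 converts this into (1.3). In particular $\|\mathrm d\phi(t)\|_{H^d}$ stays bounded, so the solution is global by Proposition A.5. $\Box$

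## 7 Proof of Theorem 1.2

In this section constants may depend on $\phi_0$. We treat $t\to+\infty$; the other direction is the same.

The quantity $\|\phi-Q\|_2$ is conserved, because
$$\partial_t|\phi-Q|^2=-2\operatorname{div}\big(Q\cdot((\phi-Q)\times\nabla\phi)\big).$$
Hence $\phi-Q$ is bounded in $H^{s_1+1}$.

Since $s_1>\sigma+3/2$, the bounds (1.6), (6.1) and (6.2) give $\psi,\nabla\psi\in L^2(\mathbb R;L^\infty)$. Also $|\nabla\mathrm d\phi|\lesssim|\nabla\psi|+(|A|+|\psi|)|\psi|$, and $A,\psi$ are bounded by Lemma A.4. Therefore
$$\Lambda(t):=\|\mathrm d\phi(t)\|_\infty+\|\nabla\mathrm d\phi(t)\|_\infty\in L^2(\mathbb R).$$

As $\partial_t\phi$ is bounded in $L^2$, interpolation shows that $\|\mathrm d\phi(t)\|_\infty$ is uniformly continuous. So it tends to zero. With the $L^2$ bound, this gives $\|\phi(t)-Q\|_\infty\to0$.

Put $u=\phi^1+i\phi^2$. For $t\ge T$ with $T$ large, we have $|\phi-Q|\lesssim|u|$. Equation (1.1) gives $\partial_tu=i(\phi^3\Delta u-u\Delta\phi^3)$, and $1-\phi^3=\frac12|\phi-Q|^2$. Moreover, $\|u\|_\infty\lesssim\|u\|_Z+\Lambda$. Thus $h=(i\partial_t+\Delta)u$ satisfies
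$$\|h\|_2\lesssim\|u\|_2\big(\|u\|_\infty\Lambda+\Lambda^2\big)\lesssim\|u\|_Z\Lambda+\Lambda^2.$$

On any interval $[T,T']$, Proposition 2.1 now gives $\|u\|_{L^2_tZ}\lesssim1+\|u\|_{L^2_tZ}^{1/2}$. Hence $u\in L^2([T,\infty);Z)$ and $h\in L^1([T,\infty);L^2)$.

It follows that $e^{-it\Delta}u(t)$ converges in $L^2$. Also $\|1-\phi^3\|_2\lesssim\|u\|_\infty\|u\|_2\to0$. Interpolation with the $H^{s_1+1}$ bound finishes the proof. $\Box$

## A Appendix

We collect here the facts about $P_N$, the gauge and local solutions that were used above.

**Lemma A.1.** (i) *Let $\varphi\in C_c^\infty(\mathbb R)$ and $\Pi=\varphi(L/N^2)$. For all $j,l,R\ge0$,*
$$|\nabla_z^j\nabla_{z'}^l\Pi(z,z')|\lesssim N^{d+j+l}(1+N\operatorname{dist}(z,z'))^{-R}.\tag{A.1}$$
*If $\mathbf v$ is a fixed smooth vector field on $M$, the kernel of $[\Pi,\nabla_{\mathbf v}]$ satisfies (A.1) with $j=l=0$.*

(ii) *The operator $L^{-1}P_1\mathrm d^*$ maps $L^1$ to $H^\infty$. Its kernel and all derivatives of its kernel are $O(\langle x-x'\rangle^{-2})$.*

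**Proof.** Let $L_M$ be the Hodge Laplacian of $M$. By the semiclassical functional calculus, $\varphi(L_M/N^2)$ is a pseudodifferential operator of order $-\infty$, with parameter $1/N$ and scalar principal symbol $\varphi(|\eta|^2)$. See [4, Section 2] and [24, Chapter 14]; the construction is the same on forms, since $L_M$ has scalar principal symbol.

Kernels of operators in this class satisfy the analogue of (A.1) on $M$. The commutator with $\nabla_{\mathbf v}$ lies in the same class, because both principal symbols are scalar. Apply these facts to $\varphi(|\xi|^2+L_M/N^2)$, which is smooth and compactly supported in $\xi\in\mathbb R^n$. Taking the Fourier transform in $\xi$ gives (i).

In (ii), only finitely many eigenforms of $M$ occur. A positive eigenvalue gives a Schwartz kernel on $\mathbb R^n$. On harmonic forms of $M$, the operator $\mathrm d^*$ differentiates only in $\mathbb R^n$, which leads to the multipliers $\xi_j|\xi|^{-2}\chi(|\xi|^2)$. Their kernels, with all derivatives, are $O(\langle\cdot\rangle^{1-n})$. This is square integrable because $n\ge3$. $\Box$

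**Lemma A.2.** (i) *Let $h$ have frequency $\mu$ and majorant $W$. Then $P_Nh$ has frequency $N$ and majorant $w(\mu,N)K_NW$. If $N\ge2$ and the form $Dh$ is a contraction of $\nabla^rh$, then $L^{-1}P_NDh$ has frequency $N$ and majorant $N^{r-2}w(\mu,N)K_NW$.*

(ii) *Let $\Pi$ be as in Lemma A.1. Suppose that $|B|+|\nabla B|\le W$ and $W(z)\lesssim(1+N\operatorname{dist}(z,z'))^{10d}W(z')$. Then*
$$|[\Pi,\nabla_B]h|\lesssim K_N(W|h|).$$

**Proof.** (i) If $\mu\ge N$, move all derivatives onto the kernel and use (A.1). If $\mu<N$, write $P_N=N^{-J}\varphi(L/N^2)L^{J/2}$, and let $L^{J/2}$ and $D$ act on $h$.

(ii) Embed $M$ isometrically in a Euclidean space. Let $\mathbf v_j$ be the gradients of the resulting coordinate functions on $X$. Then $B=\sum_j\beta_j\mathbf v_j$ with $\beta_j=B\cdot\mathbf v_j$, and $|\beta_j|+|\nabla\beta_j|\lesssim W$. For each term,
$$[\Pi,\beta\nabla_{\mathbf v}]=\beta[\Pi,\nabla_{\mathbf v}]+[\Pi,\beta]\nabla_{\mathbf v}.$$
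The first operator vanishes when $\mathbf v$ is Euclidean. Otherwise it is controlled by Lemma A.1. In the second, integrate by parts and use (A.1) together with
$$|\beta(z)-\beta(z')|\lesssim\operatorname{dist}(z,z')\,(1+N\operatorname{dist}(z,z'))^{10d}\,W(z').\qquad\Box$$

**Lemma A.3.** *Every solution $\phi\in C(I;H_Q^\infty)$ has a smooth frame satisfying (5.1). In this frame $\psi,A,A_t,\mathrm de\in C^\infty(I;H^\infty)$.*

**Proof.** The closed space-time form $F_{\alpha\beta}=-\phi\cdot(\partial_\alpha\phi\times\partial_\beta\phi)$ does not depend on a frame. Its components and all their derivatives lie in $L^1\cap L^2$. Define $A$ and $A_t$ by (5.1). They belong to $C^\infty(I;H^\infty)$ by Lemma A.1.

Let $F_t$ be the 1-form with components $F_{tj}$. Closedness means that $\mathrm dF=0$ and $\partial_tF=\mathrm dF_t$. Consequently,
$$L(\mathrm dA-F)=0,\qquad L(\partial_tA-\mathrm dA_t-F_t)=0.$$
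The operator $L$ is injective on $L^2$, so $(A_t,A)$ has curvature $F_{\alpha\beta}$. Hence frames with connection form $(A_t,A)$ exist locally, and they are unique up to a constant rotation.

The monodromy along a loop depends only on its free homotopy class. Any loop can be moved to a fixed time and then translated to infinity in $x$. There $A\to0$ and $\phi\to Q$ in $C^1$, so the monodromy is trivial. The frame is therefore global.

The stated regularity follows from
$$\psi=\mathrm d\phi\cdot e,\qquad\mathrm d\phi=\operatorname{Re}(\bar\psi e),\qquad\mathrm de=-iAe-\psi\phi,\tag{A.2}$$
and from the corresponding formula for $\partial_te$. $\Box$

**Lemma A.4.** *Suppose that at some time one of $\|\psi\|_{B^\sigma_{2,\infty}}$ and $\|\mathrm d\phi\|_{B^\sigma_{2,\infty}}$ is sufficiently small. Then at that time, for every space $E$ in (1.3),*
$$\|A\|_E\lesssim\|\psi\|_E\sim\|\mathrm d\phi\|_E.$$

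**Proof.** Put
$$\eta=\|\psi\|_2+\sup_\nu\nu^{-1}\|S_\nu\psi\|_\infty,\qquad\|f\|_*=\sup_\lambda\lambda^{-1}\|P_{\le\lambda}f\|_\infty.$$
We have $|\psi|=|\mathrm d\phi|$ and $S_\nu f\lesssim\sum_\mu S_{\nu\wedge\mu}P_\mu f$. By (1.6), $\eta$ is bounded by a multiple of either Besov norm, so it is small. Lemma A.1 gives $\|\psi\|_*+\|\mathrm d\phi\|_*+\|A\|_*\lesssim\eta$.

With the convention $P_{\le1/2}=0$, decompose a product as
$$gf=\sum_\lambda\big(P_{\le\lambda}g\,P_\lambda f+P_\lambda g\,P_{\le\lambda/2}f\big).$$
For a bounded smooth function $g$, Lemma A.2(i) yields
$$\|P_N(gf)\|_2\lesssim\sum_\lambda w(\lambda,N)\big(\|g\|_\infty\|P_\lambda f\|_2+\|P_\lambda\mathrm dg\|_2\|f\|_*\big).$$
Since $0<\sigma\le s_1<J$, it follows that
$$\|gf\|_E\lesssim\|g\|_\infty\|f\|_E+\|\mathrm dg\|_E\|f\|_*.\tag{A.3}$$

The same decomposition of $\psi\otimes\bar\psi$ gives, for $N\ge2$,
$$|A_N|\lesssim N^{-1}\sum_\lambda w(\lambda,N)\,S_{N\wedge\lambda}\psi_\lambda\cdot S_{N\wedge\lambda}\psi.$$
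Thus $\|A_N\|_2\lesssim\eta\sum_\lambda w(\lambda,N)\|\psi_\lambda\|_2$. Also $\|P_1A\|_2\lesssim\|\psi\|_2^2$. Hence $\|A\|_E\lesssim\eta\|\psi\|_E$.

Applying (A.3) to (A.2), we obtain
$$\|\psi\|_E\lesssim\|\mathrm d\phi\|_E+\eta\|\mathrm de\|_E,\qquad\|\mathrm d\phi\|_E+\|\mathrm de\|_E\lesssim\|\psi\|_E+\eta\big(\|\mathrm d\phi\|_E+\|\mathrm de\|_E\big).$$
All these norms are finite, so the terms containing $\eta$ can be absorbed. $\Box$

**Proposition A.5.** *For $\phi_0\in H_Q^\infty$, equation (1.1) has a unique solution in $C([-T,T];H^\infty_Q)$, where $T>0$ depends only on $X$ and on an upper bound for $\|\mathrm d\phi_0\|_{H^d}$.*

**Proof.** Ding and Wang [7] construct smooth local solutions on closed manifolds, and pass to Euclidean space through large tori. We make the same passage. Cut off $\phi_0$ near infinity in a chart around $Q$, and solve on $(\mathbb R/R\mathbb Z)^n\times M$.

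Let $\mathcal N_j=\sum_{l\le j}\|D^l\mathrm d\phi\|_2^2$, where $D$ is the covariant derivative. Commuting $D^l$ with the differentiated equation produces cubic terms with at most $l$ derivatives in total, and linear curvature terms of order at most $l$. The Gagliardo–Nirenberg inequalities for sections then give
$$\Big|\frac d{dt}\mathcal N_j\Big|\le C_j\big(1+\|\mathrm d\phi\|_\infty^2\big)\mathcal N_j,\qquad\|\mathrm d\phi\|_\infty^2\lesssim\mathcal N_d.$$
The constants are independent of $R\ge1$. Thus the lifespan is bounded below in terms of $\mathcal N_d(0)$, and all Sobolev norms of $\mathrm d\phi$ are bounded uniformly in $R$. The bound on $\|\partial_t\phi\|_2$ controls $\|\phi-Q\|_2$. A subsequence converges, as $R\to\infty$, to the required solution.

Uniqueness in this class is contained in the theorem of Song and Wang [17, Theorem 1.1], which covers complete domains with bounded Ricci curvature. $\Box$
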